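\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pn}{\mathbb P^n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\smin}{\sigma_{\min}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Short continuation paths]{Short continuation paths\\
Tight average complexity for solving polynomial systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How much of a random polynomial system must be read to find one of its zeros? For $n$ Gaussian equations of degree $D$, the known bound of $(\text{input size})^{1+o(1)}$ operations looks optimal. We show that the complexity of locating a zero within $1/(n\sqrt D)$ is in fact $n^{\Theta(\min(D,\,\log n/\log\log n))}$. A deterministic algorithm computes an approximate zero in the sense of Smale with $n^{O(\log n/\log\log n)}$ operations, whatever the degree, and fails with probability at most $2^{-n}$. The input size is about $4^n$ already for $D=n$. The matching lower bound applies to every algorithm.

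The algorithm follows a flow that leads from any given point to a zero along a path of expected length $O(1/\sqrt D)$, with a constant independent of the dimension. Near a coordinate point, very few monomials matter at this scale.
\end{abstract}

\maketitle

\section{Introduction}

The 17th problem of Smale (1998) asks for an algorithm that approximates one zero of a random system of $n$ complex polynomial equations in $n$ unknowns, in average time polynomial in the number $N$ of coefficients. After it was solved, the effort turned to the exponent of $N$, and Lairez (2020) brought it down to $1+o(1)$. This is the cost of reading the input, so the matter seemed closed.

However, an algorithm that looks for one zero is free to choose where to look, and it need not read everything. This article determines the complexity for equations of equal degree, up to a constant factor in the exponent. It is quasi-polynomial in $n$, and it stops growing once the degree exceeds about $\log n/\log\log n$.

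\subsection{State of the art}

We consider $n$ homogeneous equations of degree $D\ge2$ in $n+1$ variables, with Kostlan's Gaussian distribution. The input size is $N=n\binom{n+D}{D}$.

\subsubsection{Continuation methods}
Shub and Smale (1993a, 1993b, 1994) set up the average analysis of homotopy continuation. Beltr\'an and Pardo (2009, 2011) gave a randomized polynomial algorithm, and B\"urgisser and Cucker (2011) a deterministic one of cost $N^{O(\log\log N)}$. Lairez (2017) obtained a deterministic polynomial algorithm by taking the random numbers from the input. The exponent was lowered to $\frac32+o(1)$ by Armentano et al.\ (2016). Rigid continuation paths then gave $O(n^6D^4N)$ operations (Lairez 2020), and were extended to systems given by evaluation programs (B\"urgisser, Cucker and Lairez 2023). All these methods evaluate the whole system, which costs about $N$ operations for a dense input.

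\subsubsection{Local methods}
Montanari and Subag (2024) solve real Kostlan systems with $O(\sqrt{n\log n})$ spare variables by Hessian descent, in time polynomial in $N$. They also prove lower bounds on the residual reached by Lipschitz algorithms (Montanari and Subag 2026). In one variable, Sodin and Tsirelson (2006) proposed to transport the area measure to the zeros of a Gaussian entire function by a gradient flow, and Nazarov, Sodin and Volberg (2007) showed that this transport is well localized. Local truncation of a univariate polynomial is used for root finding by Moroz (2021). We know of no published algorithm for dense Gaussian systems in many variables that avoids reading the input, and of no published lower bound on the number of coefficients to be read.

\subsection{Contribution}

Put $\ell(t)=\log t/\log\log t$. Call a point \emph{$\eps$-accurate} if it lies within Fubini--Study distance $\eps/\sqrt D$ of a zero. The unit $1/\sqrt D$ is the typical distance from a fixed point to the nearest zero. For $\exp(-n^{1/4})\le\eps\le n^{-1/5}$, we prove that the average complexity of computing an $\eps$-accurate approximate zero is
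\[ n^{\Theta(\min(D,\ \ell(1/\eps)))} \]
(Theorem~\ref{thm:main}). With that many operations, a deterministic algorithm succeeds with probability at least $1-2^{-n}$. With a smaller constant in the exponent, every algorithm succeeds with exponentially small probability.

Take $\eps=1/n$. If $D\le\ell(n)$ and $D\to\infty$, then $N^{1-o(1)}$ coefficients must be read, so Lairez's bound is optimal in this range. If $D/\ell(n)\to\infty$, the complexity is $N^{o(1)}$, and it is never more than $n^{O(\ell(n))}$. We also determine the complexity of meeting the $\gamma$-criterion, the usual sufficient condition for being an approximate zero (Theorem~\ref{thm:gamma}).

Within distance $O(1/\sqrt D)$ of the point $[1:0:\dots:0]$, the monomials of degree $j$ in the last $n$ variables contribute $O(1)^j/\sqrt{j!}$ in relative size. So the degrees up to $O(\ell(1/\eps))$ suffice there. The difficulty is to find a zero that close, since for large $D$ the nearby zeros are an exponentially small fraction of all zeros. We start from a family of densities that interpolates between the uniform measure and the zeros. It is a Thom form in the manner of Mathai and Quillen (1986), and it is transported by an averaged Levenberg--Marquardt flow (Marquardt 1963). For this flow we only get the length $O(\log n/\sqrt D)$. The main new step is to subtract a divergence-free field, built from the Hessian, which cancels most of the velocity and removes the logarithm (Theorem~\ref{thm:flow}). Writing such a field as the divergence of an antisymmetric matrix is a standard device in homogenization (Avellaneda and Majda 1991).

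The results have three limits. The degrees are equal. The algorithm does not certify its output, as it ignores most of the input. And the lower bound concerns accurate points: it does not cover a point that is far from every zero but from which Newton's iteration happens to converge quickly.

\subsection{Notations and basic definitions}

\begin{description}
\item[$F$] a system $F(z)=\sum_{|\omega|=D}\sqrt{D!/\omega!}\;c_\omega z^\omega$, with $z=(z_0,\dots,z_n)$ and $c_\omega\in\C^n$. It is a \emph{Kostlan system} if the entries of the $c_\omega$ are independent and \emph{standard}, that is, of density $\pi^{-1}e^{-|c|^2}$. Then $F\circ g$ has the law of $F$ for all $g\in U(n+1)$.
\item[$|\cdot|$, $\|\cdot\|$] the Euclidean (Frobenius) norm and the operator norm.
\item[$\smin$] the least singular value.
\item[$\dist$] $\sqrt D$ times the Fubini--Study distance $d_{\mathbb P}\in[0,\pi/2]$. Lengths, divergences and the balls $B(x,r)$ refer to $\dist$. The volume $dx$ of $\Pn$ has total mass $1$.
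\item[$M_F(x)$] the maximum of $|F(z)|$ over the unit vectors $z$ with $[z]\in B(x,2)$. The point $x$ is \emph{tame} if $M_F(x)\le n$.
\item[approximate zero] a point $x$ whose projective Newton iterates $x_j$ satisfy $\dist(x_j,\zeta)\le2^{1-2^j}\dist(x,\zeta)$ for all $j$, for some zero $\zeta$.
\item[$c$, $C$] positive absolute constants that may change from line to line. We write $a\lesssim b$ for $a\le Cb$. Throughout, $n$ is larger than an absolute constant.
\item[model] a Blum--Shub--Smale machine that can request any $c_\omega$ by its index. As in Lairez (2020), rational powers of positive numbers have unit cost. Charging for powers with exponent of size $D$ would multiply the upper bound by $\log D$.
\end{description}

\section{Local geometry of a Kostlan system}

This section collects three tools: the effect of a rigid motion on the first derivatives of $F$, bounds for $F$ on small balls, and criteria for approximate zeros.

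\subsection{Jets and rigid motions}

Let $g\in U(n+1)$ and $x=[ge_0]$. The \emph{chart} at $x$ is the map $w\in\C^n\mapsto[g(1,w/\sqrt D)]$. It is $1$-Lipschitz and isometric at the origin, and it sends $w$ to a point at distance $\sqrt D\arctan(|w|/\sqrt D)$ from $x$. We write
\[ F_g(w)=F\big(g(1,w/\sqrt D)\big)=y+Jw+\tfrac12Q(w,w)+\cdots \]
and call $(y,J,Q)$ the \emph{jet} of $F$ at $x$. The tensor $(Q_{iab})$ is symmetric in $a,b$, and $Q_b$ is the matrix $(Q_{iab})_{i,a}$. For a Kostlan system, $y$, $J$ and $Q$ are independent, $y$ and $J$ have independent standard entries, and
\begin{equation}\label{eq:cov}
\E\,Q_{jab}\overline{Q_{icd}}=\eta\,\delta_{ij}(\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}),\qquad \eta=1-1/D.
\end{equation}

Another choice of $g$ for the same $x$ replaces the jet by $e^{i\theta}(y,JU,Q(U\cdot,U\cdot))$, with $U$ unitary. All the scalars and vectors that we build from the jet are equivariant for this change. So they define functions and vector fields on $\Pn$.

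For a function of $g$, let $\nabla_b$ be the Wirtinger derivative $\partial/\partial w_b$ at $w=0$ along the rigid motions $g\exp\big((we_0^*-e_0w^*)/\sqrt D\big)$, where $w\in e_0^\perp=\C^n$.

\begin{lemma}\label{lem:rules}
The operators $\nabla_1,\dots,\nabla_n$ commute, and a vector field $V$ satisfies $\dv V=2\operatorname{Re}\sum_b\nabla_bV_b$. Moreover
\begin{gather*}
\nabla_by=Je_b,\qquad \nabla_b\bar y=0,\qquad \nabla_bJ=Q_b,\qquad \nabla_bJ^*=-e_by^*,\\
\nabla_b\overline{Q_{icd}}=-\eta\,(\delta_{bc}\overline{J_{id}}+\delta_{bd}\overline{J_{ic}}).
\end{gather*}
\end{lemma}

\begin{proof}
The operator $\nabla_b$ is the left invariant field given by $e_be_0^*/\sqrt D$ in the complexified Lie algebra, and these matrices commute. The motions above move $x$ along geodesics and transport the chart's frame in parallel, which gives the divergence. Finally, $\nabla_b$ acts on $F\circ g$ as $z_0\partial_b/\sqrt D$, and its conjugate acts as $-z_b\partial_0/\sqrt D$. Apply these two operators to
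\[ F\circ g=z_0^Dy+\sqrt D\,z_0^{D-1}Jz'+\tfrac D2z_0^{D-2}Q(z',z')+\cdots,\qquad z'=(z_1,\dots,z_n).\qedhere \]
\end{proof}

\subsection{Bounds on small balls}

We use the theorem of Banach (1938): on a Hermitian space, a symmetric multilinear map has the same norm as the associated homogeneous polynomial.

\begin{lemma}\label{lem:sup}
Let $G$ be the orthogonal projection of a Kostlan system on a fixed complex subspace, fix $g$, and let $G_{g,j}$ be the part of degree $j$ of $G_g$. For $\theta\ge2\sqrt n$, with probability at least $1-2e^{-\theta^2}$,
\[ |G_{g,j}(w)|\le 3(j+1)\,\theta\,|w|^j/\sqrt{j!}\qquad\text{for all $j$ and $w$.} \]
In that case $M_G([ge_0])\le C\theta$.
\end{lemma}

\begin{proof}
For $|w|=1$, the Gaussian vector $\sqrt{j!}\,G_{g,j}(w)$ has covariance at most the identity, since $\binom DjD^{-j}\le1/j!$. Its norm therefore exceeds $\sqrt n+(j+1)\theta$ with probability at most $e^{-(j+1)^2\theta^2}$. By Banach's theorem, the maximum of $|G_{g,j}|$ on the unit sphere is at most twice its maximum on a $\frac1{2j}$-net. There is such a net with at most $(1+4j)^{2n}\le e^{2j\theta^2}$ points. A union bound leaves a failure probability of at most $\sum_{j\ge0} e^{-(j^2+1)\theta^2}\le2e^{-\theta^2}$. For the last claim, $B(x,2)$ lies in the part $|w|\le9$ of the chart.
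\end{proof}

If $[ge_0]\in B(x,1)$ and $|w|\le1$, then $|F_g(w)|\le(1+1/D)^{D/2}M_F(x)\le2M_F(x)$. By Cauchy's estimates,
\begin{equation}\label{eq:cauchy}
\|d^j_wF_g\|\lesssim M_F(x)\qquad\text{for $j\le4$, $|w|\le\tfrac12$ and $[ge_0]\in B(x,1)$.}
\end{equation}

\subsection{Approximate zeros}

\begin{lemma}\label{lem:newton}
Let $x$ be tame, with $\smin(J)\ge1/(2n)$ and $|y|\le2n^{-5}$. Then $x$ is an approximate zero, its associated zero $\zeta$ is within distance $4n|y|$, and $\smin(J)\ge1/(4n)$ at $\zeta$.
\end{lemma}

\begin{proof}
By \eqref{eq:cauchy}, the map $w\mapsto w-J^{-1}F_g(w)$ is a contraction of the ball $|w|\le4n|y|$. This gives $\zeta$. By Lemma~\ref{lem:rules} and \eqref{eq:cauchy}, $J$ varies at speed $O(n)$ along geodesics in $B(x,1)$, so $\smin(J)\ge1/(4n)$ on $B(x,n^{-3})$. At a point $x'$ of this ball, the projective Newton step is the ordinary Newton step at the origin of the chart at $x'$. By Taylor's formula, it leads to a point within $Cn^2\dist(x',\zeta)^2$ of $\zeta$. Since $Cn^2\dist(x,\zeta)\le\frac12$, the claim follows by induction.
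\end{proof}

At a regular zero $\zeta$, Smale's gamma number is
\[ \gamma(F,\zeta)=\max_{j\ge2}\big\|\tfrac1{j!}\,d_\zeta F^\dagger\, d^j_\zeta F\big\|^{1/(j-1)}. \]
It is at least $(D-1)/2$, and a point $x$ that meets the \emph{$\gamma$-criterion} $d_{\mathbb P}(x,\zeta)\gamma(F,\zeta)\le\frac16$ is an approximate zero (Shub and Smale 1993a; we use the form in Lairez 2020, \S2.5).

\begin{lemma}\label{lem:gamma}
Let $\log D\le n^{1/5}$. With probability at least $1-e^{-n}$, every zero $\zeta$ of a Kostlan system satisfies $\smin(J)\ge e^{-n^2}$ and
\[ \sqrt D\,(nD)^{1/5}\le\gamma(F,\zeta)\le nD^2\max\big(1,1/\smin(J)\big). \]
\end{lemma}

\begin{proof}
By the Kac--Rice formula (Shub and Smale 1993b), the expected number of zeros at which $(J,Q)$ has an invariant property $\mathcal P$ is $D^n\,\E[|\det J|^2\mathbf 1_{\mathcal P}]/n!$. Since $\E|\det J|^4=n!\,(n+1)!$, this is at most $D^n\sqrt{(n+1)\Pr(\mathcal P)}$. We also have $\Pr(\smin(J)^2\ge t)=e^{-nt}$ (Edelman 1988). This gives the first claim.

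By Lemma~\ref{lem:sup} on a $1$-net of $\Pn$ with at most $(16D)^n$ points, $|F|\le n$ on the unit sphere with probability $1-e^{-cn^2}$. Then $\|d^j_\zeta F\|/j!\le nD^j$ by Banach's theorem, and the upper bound on $\gamma$ follows.

For $D>n$, the lower bound follows from $\gamma\ge(D-1)/2$. For $D\le n$, let $a$ be a unit left singular vector for $\smin(J)$. The events $\smin(J)^2\ge4\log n$ and $|a^*Q|\le n/2$ have probabilities $n^{-4n}$ and at most $e^{-cn^2}$. So, outside an event of probability $n^{-n/2}$, they occur at no zero. Then $\gamma\ge\frac12\sqrt D\,\|a^*Q\|/\smin(J)\ge\frac18\sqrt{nD/\log n}$, which is enough.
\end{proof}

\section{A short flow towards the zeros}

We construct densities $p_s$ on $\Pn$ that are nearly uniform for large $s$ and concentrate on the zeros as $s\to0$. Section~\ref{sec:dens} gives a first vector field that transports them, and Section~\ref{sec:mom} describes the jet at a point drawn from $p_s$. Section~\ref{sec:corr} corrects the vector field. The outcome is Theorem~\ref{thm:flow}.

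\subsection{Interpolating densities}\label{sec:dens}

For $t>0$, put
\begin{gather*}
R_t=(t+JJ^*)^{-1},\qquad L_t=J^*R_t,\qquad v_t=L_ty,\qquad \Phi_t=y^*R_ty,\\
A_t=t(t+J^*J)^{-1}=I-L_tJ,\qquad \alpha_t=\tr A_t=t\tr R_t .
\end{gather*}
The vector $-v_t$ is the Levenberg--Marquardt step with damping $t$. The number $\alpha_t$ is a smoothed count of the singular values below $\sqrt t$. It increases with $t$, while $\alpha_t/t$ decreases. In terms of singular values, one checks that
\begin{equation}\label{eq:norms}
|A_t|^2\le\alpha_t,\qquad |L_t|^2\le\alpha_t/t,\qquad A_tJ^*=tL_t .
\end{equation}
Lemma~\ref{lem:rules} gives
\begin{equation}\label{eq:der}
\begin{aligned}
\nabla_b\log\det(t+JJ^*)&=\tr(L_tQ_b)-v_t^*e_b,\\
\nabla_bA_t&=-L_tQ_bA_t+A_te_bv_t^*,\\
\nabla_b(R_ty)&=(1+\Phi_t)R_tJe_b-R_tQ_bv_t .
\end{aligned}
\end{equation}
For $s,\tau>0$, define
\[ \rho_s(\tau)=\frac{e^{-|y|^2/s}}{s^n\,n!}\det(s\tau+JJ^*)\,e^{-\tau},\qquad p_s=\int_0^\infty\rho_s\,d\tau,\qquad L=\frac1{p_s}\int_0^\infty L_{s\tau}\,\rho_s\,d\tau, \]
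and $v=Ly$. The matrix $L$ depends only on $J$ and $s$.

\begin{proposition}\label{prop:cont}
For every system, $s\,\partial_sp_s+\sum_b\nabla_b(p_sv_b)=0$.
\end{proposition}

\begin{proof}
Let $t=s\tau$. By \eqref{eq:der}, $\nabla_bv_t=(I-A_t)e_b-\Phi_tA_te_b-L_tQ_bv_t$. In $\sum_b\nabla_b(\rho_sv_{t,b})$ the two terms in $Q$ cancel, by the symmetry of $Q$. What remains is
\[ \rho_s\big(n-\alpha_t-\alpha_t\Phi_t-|v_t|^2-y^*Jv_t/s\big). \]
Now $y^*Jv_t=|y|^2-t\Phi_t$ and $|v_t|^2=\Phi_t+t\partial_t\Phi_t$. Also $s\partial_s\rho_s=\rho_s(|y|^2/s-n+\alpha_t)$. Hence
\[ s\,\partial_s\rho_s+\sum_b\nabla_b(\rho_sv_{t,b})=\rho_s\big((\tau-1-\alpha_t)\Phi_t-t\partial_t\Phi_t\big)=-\partial_\tau(\tau\rho_s\Phi_{s\tau}). \]
Integrate over $\tau$. There is no boundary term, since $\Phi_t\det(t+JJ^*)$ is a polynomial in $t$.
\end{proof}

\subsection{The jet at a typical point}\label{sec:mom}

Let $\E_s$ and $\Pr_s$ refer to the measure on triples $(F,x,\tau)$ that has density $\rho_s$ with respect to the product of Kostlan's distribution, $dx$ and $d\tau$. Put
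\[ u=\frac s{1+s},\qquad m=nu,\qquad \lambda=sm. \]

\begin{lemma}\label{lem:mom}
The measure $\Pr_s$ is a probability. Under it, $y$, $Q$ and $(J,\tau)$ are independent, $y/\sqrt u$ is standard, and $Q$ keeps its law. Moreover:
\begin{enumerate}
\item $\E_s|L|^2\le\E_s|L_{s\tau}|^2\le\min(1,m)/s$;
\item $\E_s\alpha_t^2\le nt$ for all $t>0$;
\item $\E_s(1+\alpha_\lambda)^{-1}\le2/m$;
\item $\E_s|v-v_\lambda|\le2/\sqrt m$ if $m\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By unitary invariance we may fix $x$. Expand $\det(s\tau+JJ^*)$ in powers $(s\tau)^\kappa$ and regard $\kappa\in\{0,\dots,n\}$ as an additional random variable. The coefficient of $(s\tau)^\kappa$ is the sum of the squared moduli of the minors of size $n-\kappa$ of $J$. Its Gaussian mean is $\binom n\kappa^2(n-\kappa)!$, and the Gaussian mean of $e^{-|y|^2/s}$ is $u^n$. So the total mass is $1$, the variable $\kappa$ is binomial with parameters $(n,u)$, and given $\kappa$ the variable $\tau$ has density $\tau^\kappa e^{-\tau}/\kappa!$. Also $\E_s[\kappa\mid J,\tau]=\alpha_{s\tau}$. The claims on $y$ and $Q$ are read on the density.

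(1) By Jensen's inequality and \eqref{eq:norms}, both quantities are at most $\E_s[\kappa/(s\tau)]=\Pr_s(\kappa\ge1)/s$.

(2) The density of $J$ is proportional to $\psi(J)e^{-|J|^2}$, where $\psi=\int\det(s\tau+JJ^*)e^{-\tau}d\tau$. We have $\partial\log\psi/\partial J_{ia}=L_{ai}$ and $\sum_{i,a}\partial(R_tJ)_{ia}/\partial J_{ia}=\alpha_t^2/t$. Integration by parts gives
\[ \E_s\alpha_t^2/t=\E_s\tr(J^*R_tJ)-\E_s\tr(LR_tJ). \]
The first trace is at most $n$ and the second is nonnegative.

(3) We have $1+\alpha_{s\tau}\le(1+\tau/m)(1+\alpha_\lambda)$. By Jensen's inequality given $(J,\tau)$, the expectation is at most $\E_s[(1+\tau/m)/(1+\kappa)]=\E_s(1+\kappa)^{-1}+1/m\le2/m$.

(4) We have $|v_{s\tau}-v_\lambda|\le|\tau/m-1|\,|v_{s\tau}|$. Moreover $\E_s(\tau-m)^2\le2m+2$, and $\E_s|v_{s\tau}|^2\le1$ by (1). Apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Cancelling the velocity}\label{sec:corr}

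By Lemma~\ref{lem:mom}, $\E_s|v|^2\le\min(1,m)/(1+s)$. This bound is of order $1$ on the whole range $1/n\le s\le1$, which has length $\log n$ for the measure $ds/s$. We therefore correct $v$ when $1\le m\le n/2$. In this range, put
\begin{gather*}
K=(n/m)^{1/3},\qquad\Lambda=K^2\lambda,\qquad\alpha=\alpha_\lambda,\qquad\beta=\alpha_\Lambda,\qquad\Delta=(1+\alpha)(1+\beta),\\
B=\Lambda R_\Lambda,\qquad\hat y=By,\qquad S_{cd}=\sum_i\hat y_i\overline{Q_{icd}} .
\end{gather*}
The matrix $S$ is symmetric, so
\[ H=\frac{p_s}{\eta\Delta}\big(A_\lambda SA_\Lambda^{\mathsf T}-A_\Lambda SA_\lambda^{\mathsf T}\big) \]
is antisymmetric. It transforms as a bivector under a change of frame. Define the vector fields
\[ W_a=\frac1{p_s}\sum_b\nabla_bH_{ab},\qquad V_s=v+W . \]
Outside the range $1\le m\le n/2$, put $V_s=v$.

\begin{theorem}\label{thm:flow}
For every system and every $s>0$,
\begin{equation}\label{eq:cont}
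s\,\partial_sp_s+\tfrac12\dv(p_sV_s)=0 .
\end{equation}
Moreover, uniformly in $n$ and $D$,
\begin{equation}\label{eq:speed}
\E_s|V_s|\lesssim\min\big(s^{1/6},s^{-1/2}\big)+\min\big(ns,1/(ns)\big)^{1/2}.
\end{equation}
In particular, $\int_0^\infty\E_s|V_s|\,ds/s$ is bounded by an absolute constant.
\end{theorem}

\begin{proof}
Since the $\nabla_b$ commute, $\sum_{a,b}\nabla_a\nabla_bH_{ab}=0$. So \eqref{eq:cont} follows from Proposition~\ref{prop:cont}. Outside the range $1\le m\le n/2$, the bound \eqref{eq:speed} follows from Lemma~\ref{lem:mom}(1). Inside it, we have
\[ u\le s\le2u,\qquad u/\lambda\le1/m,\qquad K^2u\le1,\qquad\Lambda\le2m,\qquad\alpha\le\beta\le K^2\alpha . \]
By Lemma~\ref{lem:mom}(4), it is enough to prove that $\E_s|v_\lambda+W|\lesssim(m/n)^{1/6}+m^{-1/2}$.

\smallskip\noindent\emph{Step 1: expansion of $W$.}
By \eqref{eq:der},
\[ \nabla_b\log(p_s/\Delta)=\tr(\Xi Q_b)-\xi^*e_b,\qquad \nabla_b\hat y=(1+\Phi_\Lambda)BJe_b-BQ_bv_\Lambda, \]
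where
\[ \Xi=L+\frac{A_\lambda L_\lambda}{1+\alpha}+\frac{A_\Lambda L_\Lambda}{1+\beta},\qquad\xi=J^*y/s+\Xi y . \]
Write $W=W^{\lambda,\Lambda}-W^{\Lambda,\lambda}$, where $W^{t,t'}$ comes from the term $A_tSA_{t'}^{\mathsf T}$ of $H$. Fix one of the two pairs $(t,t')$. Put $A=A_t$, $A'=A_{t'}$ and $\Gamma=\alpha_{t'}A+AA'$. Leibniz's rule gives $W^{t,t'}=(T_0+T_1+T_2)/(\eta\Delta)$, with
\begin{align*}
T_0&=-\eta\Lambda\,\Gamma v_\Lambda,\\
T_1&=-AS\,\overline{A'\xi}+AA'S\,\overline{v_t}+\alpha_{t'}AS\,\overline{v_{t'}}
+(1+\Phi_\Lambda)\Big(\sum_{i,c,d}A_{ac}\overline{Q_{icd}}\,(BJA')_{id}\Big)_a,\\
(T_2)_a&=\sum_{j,c',b,i,c,d} Z_{ajc'bicd}\;Q_{jc'b}\overline{Q_{icd}},
\end{align*}
where
\begin{align*}
Z_{ajc'bicd}={}&\Xi_{c'j}A_{ac}A'_{bd}\,\hat y_i-(L_t)_{aj}A_{c'c}A'_{bd}\,\hat y_i\\
&-(L_{t'})_{bj}A_{ac}A'_{c'd}\,\hat y_i-B_{ij}A_{ac}A'_{bd}\,(v_\Lambda)_{c'} .
\end{align*}
The term $T_0$ comes from the derivative of $\bar Q$, with $J^*\hat y=\Lambda v_\Lambda$. The four terms of $T_1$, and those of $Z$, come from the derivatives of $p_s/\Delta$, $A$, $A'$ and $\hat y$, in this order.

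\smallskip\noindent\emph{Step 2: three error terms.}
Put $\chi=\sqrt u\,|\Xi|$ and
\[ \cE_1=\frac1K\sqrt{\frac\beta m},\qquad\cE_2=\frac{1+\chi}{\sqrt{1+\alpha}}+\frac1{\sqrt m},\qquad\cE_3=\sqrt{\frac\Lambda{1+\alpha}} . \]
By \eqref{eq:norms}, $|\Xi|\le|L|+2(\lambda(1+\alpha))^{-1/2}$. So Lemma~\ref{lem:mom} gives $\E_s\chi^2\lesssim1$ and $\E_s\beta\le\sqrt{n\Lambda}\lesssim Km$, and then
\[ \E_s\cE_1\lesssim K^{-1/2},\qquad\E_s\cE_2\lesssim m^{-1/2},\qquad\E_s\cE_3\lesssim K\sqrt s . \]
The first and third bounds are of order $(m/n)^{1/6}$. It remains to show that $\E_s[\,|v_\lambda+W|\mid J\,]\lesssim\cE_1+\cE_2+\cE_3$.

Write $\langle\cdot\rangle$ for the $L^2$ norm over $y$, given $J$. A vector $Gy$, with $G$ a function of $J$, has $\langle Gy\rangle=\sqrt u\,|G|$. Hence
\begin{gather*}
\langle\hat y\rangle\le\sqrt{u\beta},\qquad\langle v_t\rangle\le\sqrt{u\alpha_t/t}\le\sqrt{\alpha/m},\qquad\langle v_\Lambda\rangle\le\cE_1,\\
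\langle\Xi\hat y\rangle\le\chi,\qquad\langle A'\xi\rangle\le\chi+\sqrt{u\Lambda\alpha_{t'}}/s .
\end{gather*}
The mean of $\Phi_\Lambda$ given $J$ is $u\beta/\Lambda$. We also have $|B|\le\sqrt\beta$ and $\|BJ\|\le\sqrt\Lambda$. Products of two norms that depend on $y$ are averaged with the Cauchy--Schwarz inequality.

\smallskip\noindent\emph{Step 3: fluctuations over $Q$.}
The tensor $Q$ is the image of a standard tensor by a linear map of norm at most $\sqrt2$. So the standard deviation of a form that is linear in $\bar Q$, or bilinear in $(Q,\bar Q)$, is at most twice the Euclidean norm of its coefficients. In each term of $T_1$ and $Z$, the coefficients form a tensor product, whose norm is the product of the norms. After division by $\Delta$ and averaging over $y$, the four terms of $T_1$ contribute at most a constant times
\begin{align*}
\Delta^{-1}\sqrt{\alpha_t\,u\beta}\,\big(\chi+\sqrt{u\Lambda\alpha_{t'}}/s\big)&\lesssim\cE_2+\cE_3,\\
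\Delta^{-1}\sqrt{\alpha\cdot u\beta\cdot\alpha/m}&\lesssim\cE_2,\\
\Delta^{-1}\alpha_{t'}\sqrt{\alpha_t\cdot u\beta\cdot u\alpha_{t'}/t'}&\le u\sqrt{\beta/\lambda}\le\cE_1,\\
\Delta^{-1}(1+u\beta/\Lambda)\sqrt{\Lambda\alpha\beta}&\lesssim\cE_3+\cE_1 .
\end{align*}
Similarly, $T_2$ contributes at most a constant times $\Delta^{-1}\beta\sqrt\alpha\,(\chi+\sqrt{\alpha/m})\lesssim\cE_2$.

\smallskip\noindent\emph{Step 4: the mean over $Q$.}
The term $T_1$ is centered. Contracting $Z$ with \eqref{eq:cov}, and using $\tr B=\beta$, we find
\begin{equation}\label{eq:mean}
\E_QW^{t,t'}=-\frac{\alpha\beta+\tr(A_\lambda A_\Lambda)}\Delta\,L_t\hat y+\frac\Gamma\Delta\big(\Xi\hat y-L_{t'}\hat y-\Lambda v_\Lambda-\beta v_\Lambda\big).
\end{equation}
We start with the second term. We have $\|\Gamma\|\le1+\alpha_{t'}\le1+\beta$ and $|L_{t'}\hat y|\le|v_\lambda|$. So its first three parts contribute at most
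\[ \frac{\chi+(1+\Lambda)\sqrt{\alpha/m}}{1+\alpha}\lesssim\cE_2+\cE_3 . \]
If $t'=\lambda$, the last part has norm at most $|v_\Lambda|$. If $t'=\Lambda$, then $\Gamma=(\beta+A_\Lambda)A_\lambda$ and $A_\lambda v_\Lambda=K^{-2}A_\Lambda v_\lambda$. So the last part contributes at most $\beta K^{-2}\sqrt{\alpha/m}/(1+\alpha)\le\cE_1$.

In the first term of \eqref{eq:mean}, the fraction differs from $1$ by at most $2/(1+\alpha)$. Replacing it by $1$ costs $O(\cE_2)$. The first terms of $W^{\lambda,\Lambda}$ and $-W^{\Lambda,\lambda}$ then add up to
\[ -L_\lambda\hat y+L_\Lambda\hat y=-A_\Lambda v_\lambda+A_\Lambda v_\Lambda=-v_\lambda+(I-A_\lambda+A_\Lambda)v_\Lambda . \]
This is $-v_\lambda$, up to a vector that contributes at most $2\cE_1$.
\end{proof}

\section{Numerical continuation}

We now turn the flow into an algorithm. Fix $\exp(-n^{1/4})\le\eps\le n^{-1/5}$ and put $\nu=\max(n,1/\eps)$. A quantity is \emph{moderate} if it is bounded by $\nu^C$. We do not try to stay close to an exact trajectory. Section~\ref{sec:step} shows instead that an Euler step nearly respects the densities $p_s$, and Section~\ref{sec:walk} chains the steps. A small random move after each step makes the process insensitive to truncation, which is used in Section~\ref{sec:trunc}.

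\subsection{One step}\label{sec:step}

Given $s$ and a step size $h$, a \emph{step} from $x=[ge_0]$ consists of two moves. First go to
\[ \mathsf E(x)=\big[g\big(1,-hV_s/(2\sqrt D)\big)\big]. \]
Then go to a uniformly distributed point of the ball $\{x':\sqrt D\sin d_{\mathbb P}(x',\mathsf E(x))\le h^2\}$. In a unitary frame at its center, such a point is $[(1-|w|^2/D)^{1/2}:w/\sqrt D]$, with $w$ uniform in the ball of radius $h^2$ of $\C^n$. One obtains $w$ by normalizing a standard vector of $\C^{n+1}$ and dropping a coordinate. Comparing the volumes of concentric balls shows that
\begin{equation}\label{eq:tv}
\text{if the centers are $\delta$ apart, the two laws are within $2n\delta/h^2$ in total variation.}
\end{equation}

The vector $V_s$ is computed from the jet with $n^{O(1)}$ operations. Indeed, $\det(t+JJ^*)$ and $\det(t+JJ^*)L_t$ are polynomials in $t$ of degree at most $n$, so $L$ is obtained by interpolation. The field $W$ is given by Step~1 above.

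\begin{lemma}\label{lem:smooth}
Let $\nu^{-14}\le s\le\nu^2$. On jets of norm $n^{O(1)}$, the vector $V_s$ and its derivatives of order at most $2$ with respect to the jet are moderate. So are the first and second derivatives of $\log p_s$ with respect to the jet and to $s$.
\end{lemma}

\begin{proof}
The function $\psi$ from Lemma~\ref{lem:mom} equals $|\Psi(J)|^2$, where the vector $\Psi$ lists the minors of size $n-\kappa$ of $J$, for all $\kappa$, with weights $\sqrt{\kappa!\,s^\kappa}$. Differentiating with respect to an entry of $J$ sends the minors involving that entry to distinct minors of the next smaller size, up to sign. So each partial derivative of order $j$ of $\Psi$ has norm at most $s^{-j/2}|\Psi|$. The operator $s\partial_s$ multiplies each coordinate by at most $n$. This takes care of $\log p_s$ and $L$. The other ingredients of $V_s$ are polynomials in the jet, in $1/s$, in $1/(1+\alpha)$ and $1/(1+\beta)$, and in resolvents at $\Lambda\ge\lambda\ge1/n$.
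\end{proof}

\begin{proposition}\label{prop:step}
There is a constant $C_1$ such that the following holds for $h\le\nu^{-C_1}$ and $\nu^{-13}\le s\le\nu^2$. For every system, a step sends the restriction of $p_s\,dx$ to the tame points to a measure at most $(1+h^2\nu^{C_1})\,p_{(1-h)s}\,dx$.
\end{proposition}

\begin{proof}
Work in the chart at a tame point $x$. The volume has density proportional to $(1+|w|^2/D)^{-n-1}$. The derivatives of bounded order of the metric are moderate for $|w|\le\frac12$, uniformly in $D$. By \eqref{eq:cauchy} and Lemma~\ref{lem:smooth}, the first two derivatives of $\log p_s$ and of the coordinate expression $\tilde V$ of $V_s$ are moderate there too. The map $\mathsf E$ reads
\[ w\longmapsto w+\frac{a}{1-w^*a/(D+|w|^2)},\qquad a=-\tfrac h2\tilde V(w). \]
It differs from the identity by $h\nu^{O(1)}$ in $C^1$ norm. Two tame points with the same image are close, so $\mathsf E$ is injective on the tame points.

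Its Jacobian at $x$, for the volume, is $1-\frac h2\dv V_s+O(h^2\nu^C)$. With $s'=(1-h)s$, Taylor's formula and \eqref{eq:cont} give
\[ \log\frac{p_{s'}(\mathsf E(x))\operatorname{Jac}\mathsf E(x)}{p_s(x)}=-\frac h{p_s}\Big(s\,\partial_sp_s+\tfrac12\dv(p_sV_s)\Big)+O(h^2\nu^C)=O(h^2\nu^C). \]
This proves the claim for the first move. The second move has a symmetric kernel, so it replaces a density by its averages over balls of radius at most $2h^2$. On the balls that matter, $\log p_{s'}$ varies by $O(h^2\nu^C)$.
\end{proof}

\subsection{The walk}\label{sec:walk}

From now on, $h=\nu^{-C_1-2}$.

\begin{algorithm}[Walk]\leavevmode
\begin{description}
\item[Input] A system $F$.
\item[Output] A point of $\Pn$.
\end{description}
\begin{enumerate}
\item Set $x\gets[e_0]$ and $s\gets\nu^2$.
\item While $s>\nu^{-13}$, make a step from $x$ and set $s\gets(1-h)s$.
\item Return $x$.
\end{enumerate}
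\end{algorithm}

Let $x_0,\dots,x_T$ and $s_0,\dots,s_T$ be the successive values of $x$ and $s$. The number of steps satisfies $T\le16h^{-1}\log\nu$.

\begin{proposition}\label{prop:walk}
There is an absolute constant $r$ such that, for a Kostlan system, with probability at least $7/8$, all the $x_j$ lie in $B([e_0],r)$ and the jet at $x_T$ satisfies $|y|\le\frac12\nu^{-5}$ and $\smin(J)\ge2/n$.
\end{proposition}

\begin{proof}
By unitary invariance, we may start from a uniform point $x_0$, independent of $F$, and bound the distances to $x_0$. Kill the walk at the start with probability $1-\min(1,p_{s_0})$. Since $p_s\ge e^{-|y|^2/s}$, this happens with probability at most $n/s_0$. Kill it also when it reaches a point that is not tame. By Proposition~\ref{prop:step}, the law of $(F,x_j)$ on the event of being alive is at most $2\Pr_{s_j}$.

We have $p_s\le(1+|J|^2/s)^n$, so the Gaussian mean of $p_{s_j}^2$ is $\nu^{O(n)}=\exp(O(n^{5/4}))$. By Lemma~\ref{lem:sup} and the Cauchy--Schwarz inequality, the point $x$ fails to be tame with $\Pr_{s_j}$-probability at most $e^{-cn^2}$. So the walk is killed with probability $o(1)$.

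The expected distance travelled while alive is at most
\[ \sum_{j<T}\big(h\,\E_{s_j}|V_{s_j}|+2h^2\big). \]
By \eqref{eq:speed}, this is bounded by an absolute constant, since the $s_j$ form a geometric sequence of ratio $1-h$. Markov's inequality gives $r$ such that the distance exceeds $r$ with probability at most $1/10$.

Finally, $\E_{s_T}|y|^2\le\nu^{-12}$. If $\smin(J)<2/n$, then $\alpha_t\ge\frac12$ for $t=4/n^2$. By Lemma~\ref{lem:mom}(2), this has $\Pr_{s_T}$-probability at most $16/n$.
\end{proof}

\subsection{Truncation}\label{sec:trunc}

Let $k=\lceil C_2\ell(\nu)\rceil$, where $C_2$ is a large constant. Let $F^{(i)}$ be the sum of the terms of $F$ with $\omega_i\ge D-k$. The following algorithm takes its random numbers from the input, an idea of Lairez (2017).

\begin{algorithm}[Solve]\leavevmode
\begin{description}
\item[Input] A system $F$ and an accuracy $\eps$.
\item[Output] A point of $\Pn$, or failure.
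\end{description}
\begin{enumerate}
\item If $D\le2k+2$, run the algorithm of Lairez (2017), apply $\lceil C\log n\rceil$ Newton iterations to its output, and return the result.
\item Otherwise, for $i=0,\dots,n$:
\begin{enumerate}
\item Run Walk on $F^{(i)}$, starting from $[e_i]$. Use the entries of the $c_\omega$ with $\omega_i=D-k-1$ as standard random numbers. Let $x$ be the output and $(y,J,Q)$ the jet of $F^{(i)}$ at $x$.
\item If $\sqrt D\sin d_{\mathbb P}(x,[e_i])\le r$, $|y|\le\nu^{-5}$ and $JJ^*-n^{-2}I$ is positive definite, return $x$.
\end{enumerate}
\item Report failure.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:upper}
On a Kostlan system, Solve performs $n^{O(\min(D,\ell(1/\eps)))}$ operations on average. With probability at least $1-2^{-n}$, it returns an approximate zero within distance $\eps$ of its associated zero.
\end{theorem}

\begin{proof}
Note that $k\lesssim\ell(1/\eps)$ and $k+1\le\sqrt n$. Suppose first that $D\le2k+2$. The algorithm of Lairez (2017) is deterministic and almost surely returns an approximate zero, after $O(nD^{3/2}N^2)=n^{O(D)}$ operations on average. The Newton iterations bring the distance to the zero below $e^{-3n^2}$. On the event of Lemma~\ref{lem:gamma}, the result meets the $\gamma$-criterion, so it is an approximate zero.

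Suppose now that $D>2k+2$.

\emph{Cost.} The system $F^{(i)}$ is $z_i^{D-k}$ times a system of degree $k$. Choosing a representative with $z_i>0$, we compute its jet at a point with $n^{O(k)}$ operations. Since $\log\log\nu\le\frac14\log n$, we have $n^{k/2}\ge\nu^{2C_2}$. So for $C_2$ large, $T\le n^{k/2}$, and the cost is $n^{O(k)}$. There are $\binom{n+k}{k+1}\ge n^{k/2}$ exponents with $\omega_i=D-k-1$, which supplies enough random numbers.

\emph{Correctness.} The ball $B([e_i],2r+2)$ lies in the part $|w|\le4r+4$ of the chart at $[e_i]$, because $D$ is large. In this chart, $F^{(i)}$ is the Taylor polynomial of degree $k$ of $F$. Apply Lemma~\ref{lem:sup} at the $n+1$ coordinate points, with $\theta=cn$ and $c$ small. We obtain an event $\mathcal G$, of probability $1-e^{-cn^2}$, on which
\[ |F|\le n\qquad\text{and}\qquad|F-F^{(i)}|\le nC^k/\sqrt{k!}\le\nu^{-C_2/3} \]
at all unit vectors over $B([e_i],2r+2)$. On $\mathcal G$, the points of $B([e_i],2r)$ are tame, and by \eqref{eq:cauchy} the jets of $F$ and $F^{(i)}$ at these points differ by $O(\nu^{-C_2/3})$ in operator norm. A point returned in step (2b) lies in $B([e_i],2r)$. It therefore satisfies the hypotheses of Lemma~\ref{lem:newton} for $F$, and its distance to the zero is at most $8n\nu^{-5}\le\eps$.

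\emph{Probability of success.} The random numbers used in trial $i$ are independent of $F^{(i)}$. So this trial has the law of a walk on $F^{(i)}$ with external randomness, which we couple with a walk on $F$ from the same point. Suppose that $\mathcal G$ holds and that both walks are at the same point of $B([e_i],r)$. By Lemma~\ref{lem:smooth}, the centers of their next random moves are within $\nu^{C-C_2/3}$. By \eqref{eq:tv}, the walks can be kept together for this step, except with probability $2nh^{-2}\nu^{C-C_2/3}$. For $C_2$ large, the sum of these probabilities over the $T$ steps is $o(1)$. By Proposition~\ref{prop:walk}, trial $i$ passes the test (2b) with probability at least $3/4$.

Trial $i$ depends only on the $c_\omega$ with $\omega_i\ge D-k-1$. Since $D>2k+2$, these sets are disjoint and the trials are independent. The total failure probability is at most $4^{-n-1}+e^{-cn^2}\le2^{-n}$.
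\end{proof}

\section{Average complexity for random dense polynomial systems}

It remains to show that no algorithm does essentially better. At most points, the unread coefficients make $F$ too uncertain for the point to be accurate. Section~\ref{sec:conc} shows that there is no zero near the other points. Section~\ref{sec:lower} deduces the lower bound, and Section~\ref{sec:main} concludes.

In this section, $\eps$ is in the same range as before, and we put
\[ k=\min\big(D,\lfloor\ell(1/\eps)\rfloor\big),\qquad q=\Big\lfloor\Big(\frac n{(k\log n)^2}\Big)^k\Big\rfloor,\qquad j_0=\Big\lceil\frac{2n}{k\log^2n}\Big\rceil . \]
Then $n^{k/3}\le q\le n^k$ and $q\,k!/j_0^k\le\frac12$. Moreover $j_0\log(nq)=o(n)$.

\subsection{Points where few monomials matter}\label{sec:conc}

For a unit vector $z$, let $\pi_z(\omega)=\frac{D!}{\omega!}|z^\omega|^2$. This is the multinomial law of $D$ independent draws of an index $j$ with probabilities $|z_j|^2$. Call $[z]$ \emph{concentrated} if $\pi_z(\cS)>1-\eps$ for some set $\cS$ of at most $q$ exponents.

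Let $\mu_0\ge\mu_1\ge\dots\ge\mu_n$ be the numbers $D|z_j|^2$ in decreasing order. The coordinate of $\omega$ that corresponds to $\mu_1$ is binomial with variance at least $\mu_1/2$. Hence
\begin{equation}\label{eq:atom}
\max_\omega\pi_z(\omega)\lesssim\mu_1^{-1/2}.
\end{equation}
We also recall that, for a uniform point of $\Pn$, any $n$ of the numbers $D|z_j|^2$ have joint density $n!/D^n$ on their simplex.

\begin{lemma}\label{lem:conc}
At a concentrated point, $\mu_1\lesssim q^2$ and $\sum_{j>j_0}\mu_j\le\frac14$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:atom}. Suppose that the second fails. Put $\mu'_j=\min(\mu_j,\mu_{j_0})$ and $M=\sum_j\mu'_j$. Then $M>\frac14$ and $\mu'_j/M\le1/j_0$. Since $\mu'_j/(4M)\le\mu_j$, each draw can be generated as follows: with probability $1/(4D)$ it is \emph{flat} and follows the law $\mu'/M$, and otherwise it follows some other fixed law.

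There are exactly $k$ flat draws with probability
\[ \binom Dk(4D)^{-k}\Big(1-\frac1{4D}\Big)^{D-k}\ge\tfrac34(4k)^{-k}. \]
Given this and the other draws, each exponent $\omega$ has probability at most $k!/j_0^k$. So a set of $q$ exponents misses a mass of at least $\frac38(4k)^{-k}$. This is at least $\eps$, because $k\le\ell(1/\eps)$ and $\eps$ is small. So the point is not concentrated.
\end{proof}

\begin{proposition}\label{prop:nozero}
With probability at least $1-e^{-cn}$, a Kostlan system has no zero within distance $\frac14$ of a concentrated point.
\end{proposition}

\begin{proof}
Let $[z]$ be within distance $\frac14$ of a concentrated point. By Lemma~\ref{lem:conc} and the triangle inequality, we can set one index aside and split the others in two groups: $j_0$ indices with $D|z_j|^2\le Cq^2$, and $n-j_0$ indices with $\sum D|z_j|^2\le(\frac12+\frac14)^2$. The expected number of zeros in a fixed set is $D^n$ times its volume. Here it is at most
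\[ (n+1)\binom n{j_0}\,n!\,(Cq^2)^{j_0}\,\frac{(9/16)^{n-j_0}}{(n-j_0)!}\le(n+1)(Cn^2q^2)^{j_0}(9/16)^n\le e^{-cn}.\qedhere \]
\end{proof}

\subsection{The lower bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Consider an algorithm, possibly randomized and of unlimited computing power, that adaptively reads at most $q$ of the vectors $c_\omega$ of a Kostlan system. Its output is $\eps$-accurate with probability at most $e^{-cn}$.
\end{theorem}

\begin{proof}
We may assume that the algorithm is deterministic and reads a set $\cS$ of exactly $q$ exponents. Let $x=[z]$ be its output, with $|z|=1$. Write $F=F'+F''$, where $F'$ is the part that was read. The answers are $q$ independent standard vectors. Given the answers, $x$ and $F'$ are fixed, and the coefficients of $F''$ are still independent and standard.

We first claim that, with probability $1-e^{-cn}$,
\begin{equation}\label{eq:local}
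|F|\lesssim\sqrt{nk\log n}\qquad\text{at all unit vectors over $B(x,1)$.}
\end{equation}
Take a maximal $1$-separated subset of $\{\mu_1\le q^6\}$. The balls of radius $\frac12$ around its points are disjoint and have volume at least $(16D)^{-n}$. They lie in $\{\mu_1\le4q^6\}$, which has volume at most $(n+1)!\,(4q^6/D)^n$. So the subset has $\exp(O(nk\log n))$ points. Lemma~\ref{lem:sup} and a union bound prove \eqref{eq:local} simultaneously for all $x$ with $\mu_1\le q^6$.

If $\mu_1>q^6$ at $x$, then $\mu_1\ge q^6/4$ on $B(x,1)$. By \eqref{eq:atom}, the set $\cS$ has mass $O(q^{-2})$ at every point of this ball. With probability $1-e^{-cn}$ we have $\sum_{\omega\in\cS}|c_\omega|^2\le2nq$, and then $|F'|\le\sqrt n$ on the ball by the Cauchy--Schwarz inequality. Lemma~\ref{lem:sup}, applied given the answers, yields $M_{F''}(x)\lesssim\sqrt n$ with probability $1-e^{-cn}$. This proves the claim.

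If $x$ is $\eps$-accurate and \eqref{eq:local} holds, Cauchy's estimate in the chart at $x$ gives
\[ |F(z)|\le C\eps\sqrt{nk\log n}\le\tfrac12\sqrt{\eps n}. \]
Suppose that $x$ is not concentrated. Given the answers, $F(z)$ is Gaussian with covariance $(1-\pi_z(\cS))I\ge\eps I$. Its density is at most $(\pi\eps)^{-n}$, so the last inequality has probability at most $(n/4)^n/n!\le(e/4)^n$. The case of a concentrated output is covered by Proposition~\ref{prop:nozero}.
\end{proof}

With $\eps=1/n$, $D\le\ell(n)$ and $D\to\infty$, we have $q=n^{(1-o(1))D}=N^{1-o(1)}$, as announced in the introduction.

\subsection{Conclusion}\label{sec:main}

\begin{theorem}[Main result]\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $n\ge C$, $D\ge2$ and $\exp(-n^{1/4})\le\eps\le n^{-1/5}$. Let $F$ be a Kostlan system of $n$ equations of degree $D$, and put $d=\min(D,\ell(1/\eps))$.
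\begin{enumerate}
\item The deterministic algorithm Solve performs at most $n^{Cd}$ operations on average. It returns an $\eps$-accurate approximate zero of $F$ with probability at least $1-2^{-n}$.
\item Every algorithm that returns an $\eps$-accurate point with probability at least $\frac12$ reads at least $n^{cd}$ coefficients on average.
\end{enumerate}
In particular, for every degree, an approximate zero can be computed with $n^{O(\log n/\log\log n)}$ operations and failure probability at most $2^{-n}$.
\end{theorem}

\begin{proof}
The first part is Theorem~\ref{thm:upper}. For the second, stop the algorithm when it asks for more than $q$ vectors. By Theorem~\ref{thm:lower}, this happens with probability at least $\frac12-e^{-cn}$, and $q\ge n^{k/3}$. For the last claim, take $\eps=1/n$.
\end{proof}

The $\gamma$-criterion prescribes its own accuracy, which gives a statement with no free parameter.

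\begin{theorem}\label{thm:gamma}
Let $2\le D\le\exp(n^{1/5})$. The average complexity of computing, with probability at least $\frac12$, a point that meets the $\gamma$-criterion for a Kostlan system is $n^{\Theta(\min(D,\,\ell(nD)))}$.
\end{theorem}

\begin{proof}
On the event of Lemma~\ref{lem:gamma}, a point that meets the criterion is $(nD)^{-1/5}$-accurate. So the lower bound follows from Theorem~\ref{thm:lower}, as above.

For the upper bound, run Solve with $\eps=(nD)^{-5}$. If it stops at step (1), we have seen that the output meets the criterion with high probability. Otherwise, with high probability, the associated zero has $\smin(J)\ge1/(4n)$ by Lemma~\ref{lem:newton}. Then $\gamma\le4n^2D^2$ by Lemma~\ref{lem:gamma}, and the criterion holds again.
\end{proof}

\section*{References}
\begingroup\small\raggedright\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

D. Armentano, C. Beltr\'an, P. B\"urgisser, F. Cucker and M. Shub (2016). Condition length and complexity for the solution of polynomial systems. \emph{Found. Comput. Math.} 16.

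M. Avellaneda and A. Majda (1991). An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows. \emph{Comm. Math. Phys.} 138.

S. Banach (1938). \"Uber homogene Polynome in $(L^2)$. \emph{Studia Math.} 7.

C. Beltr\'an and L. M. Pardo (2009). Smale's 17th problem: average polynomial time to compute affine and projective solutions. \emph{J. Amer. Math. Soc.} 22.

C. Beltr\'an and L. M. Pardo (2011). Fast linear homotopy to find approximate zeros of polynomial systems. \emph{Found. Comput. Math.} 11.

P. B\"urgisser and F. Cucker (2011). On a problem posed by Steve Smale. \emph{Ann. of Math.} 174.

P. B\"urgisser, F. Cucker and P. Lairez (2023). Rigid continuation paths II. Structured polynomial systems. \emph{Forum Math. Pi} 11.

A. Edelman (1988). Eigenvalues and condition numbers of random matrices. \emph{SIAM J. Matrix Anal. Appl.} 9.

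P. Lairez (2017). A deterministic algorithm to compute approximate roots of polynomial systems in polynomial average time. \emph{Found. Comput. Math.} 17.

P. Lairez (2020). Rigid continuation paths I. Quasilinear average complexity for solving polynomial systems. \emph{J. Amer. Math. Soc.} 33. arXiv:1711.03420.

D. Marquardt (1963). An algorithm for least-squares estimation of nonlinear parameters. \emph{J. Soc. Indust. Appl. Math.} 11.

V. Mathai and D. Quillen (1986). Superconnections, Thom classes, and equivariant differential forms. \emph{Topology} 25.

A. Montanari and E. Subag (2024). On Smale's 17th problem over the reals. arXiv:2405.01735.

A. Montanari and E. Subag (2026). Tight Lipschitz hardness for solving random polynomial equations. arXiv:2611.28390.

G. Moroz (2021). Fast real and complex root-finding methods for well-conditioned polynomials. arXiv:2102.04180.

F. Nazarov, M. Sodin and A. Volberg (2007). Transportation to random zeroes by the gradient flow. \emph{Geom. Funct. Anal.} 17.

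M. Shub and S. Smale (1993a). Complexity of B\'ezout's theorem I. Geometric aspects. \emph{J. Amer. Math. Soc.} 6.

M. Shub and S. Smale (1993b). Complexity of B\'ezout's theorem II. Volumes and probabilities. In \emph{Computational Algebraic Geometry}, Birkh\"auser.

M. Shub and S. Smale (1994). Complexity of B\'ezout's theorem V. Polynomial time. \emph{Theoret. Comput. Sci.} 133.

S. Smale (1998). Mathematical problems for the next century. \emph{Math. Intelligencer} 20.

M. Sodin and B. Tsirelson (2006). Random complex zeroes, II. Perturbed lattice. \emph{Israel J. Math.} 152.

\endgroup
\end{document}
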